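\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem*{bthm}{Main Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calO}{\mathcal O}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bg}{\bar g}

\title{Einstein metrics on flip manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

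\begin{document}

\begin{abstract}
We construct Einstein metrics on closed manifolds which are glued from
products of hyperbolic manifolds by exchanging base and fibre along the
boundary. In every dimension $n\geq 5$ this gives infinitely many closed
aspherical Einstein manifolds with holonomy $\mathrm{SO}(n)$ and with a
nontrivial geometric decomposition. The pieces are modelled on the rank
two symmetric spaces $\HH^{p+1}\times\HH^q$ and $\HH^p\times\HH^{q+1}$,
where $p,q\geq2$ are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether an Einstein metric is compatible with a
nontrivial geometric decomposition. Suppose that a closed aspherical
manifold can be cut along $\pi_1$-injective hypersurfaces into locally
symmetric pieces, but is not homotopy equivalent to a locally symmetric
space. Can it be Einstein? In dimension three the answer is no, since
Einstein metrics have constant curvature. In dimension four, Di Cerbo
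\cite{DiC} proved that none of the extended graph manifolds of Frigerio,
Lafont and Sisto \cite{FLS} is Einstein. From dimension five on there is
no known obstruction, but to our knowledge no example has been found
either. We show that the answer is yes in each of these dimensions.

The question is tied to the scarcity of closed Einstein manifolds with
negative scalar curvature; see \cite{Bes} for the classical theory and
\cite{LeB} for a recent account. Besides locally symmetric spaces, the
K\"ahler--Einstein metrics of Aubin and Yau \cite{Aub,Yau}, and products
of other examples, we know of two sources. One is the Dehn filling of
hyperbolic cusps, due to Anderson \cite{And} and Bamler \cite{Bam}. The
other consists of the branched covers treated by Fine and Premoselli
\cite{FP} in dimension four, and by Hamenst\"adt and J\"ackel \cite{HJ}
in all dimensions $n\geq4$. Both constructions modify a real hyperbolic
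manifold along a submanifold of codimension two, and the Einstein metric
is almost hyperbolic away from that submanifold.

The manifolds studied here are built from pieces of rank two. Let $N_1$
and $N_2$ be compact hyperbolic manifolds with totally geodesic boundary,
of dimensions $p+1$ and $q+1$. Our basic example is
\[
M=\del(N_1\times N_2)=(N_1\times\del N_2)\cup(\del N_1\times N_2).
\]
The first face is modelled on $\HH^{p+1}\times\HH^q$ and the second on
$\HH^p\times\HH^{q+1}$, so the two geometries are different if $p\neq q$.
More generally, one can glue any number of products $N\times F$ by maps
which interchange $\del N$ and $F$. When $p=q=1$ the results are the flip
graph manifolds of Kapovich and Leeb \cite{KL}, and we keep their name.

The outline of the proof is that of \cite{FP,HJ}: one inserts an exact
model solution into a wide tubular neighbourhood, and removes the error
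by a perturbation argument. As in \cite{HJ}, the wide neighbourhoods come
from subgroup separability, and the error is made small in $L^2$ as well
as uniformly. Three points need new arguments. The first is to find the
model, since the Einstein metrics on adjacent pieces do not even induce
the same metric on their common boundary. The second is that the model
has some positive sectional curvature, and that this cannot be avoided.
The usual criterion for the linearized operator to be invertible is
therefore not available. The third occurs when $p$ or $q$ equals $2$, as
it must in dimensions five and six: the moduli of a surface factor then
give rise to small eigenvalues.

The model is a complete doubly warped Einstein metric on
$\RR\times\HH^p\times\HH^q$. At one end it converges to
$\HH^{p+1}\times\HH^q$ and at the other to $\HH^p\times\HH^{q+1}$. We
obtain it by a two-parameter shooting argument. The underlying system of
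ordinary differential equations is classical, and for factors of positive
curvature it was analyzed by B\"ohm \cite{Boh}. Two-ended solutions with
negatively curved cross-sections and conformally compact ends were
considered by Maldacena and Maoz \cite{MM}. The solution needed here is
not explicit, but its radial curvatures turn out to be monotone. This
gives just the inequalities which make the curvature term in Koiso's
Weitzenb\"ock formula \cite{Koi} nonnegative. The moduli of surface
factors are removed by working with orbifolds.

For the perturbation we use the Bianchi gauge of \cite{Biq}. Given a
background metric $g$, put $B^g(h)=\delta^gh+\frac12d\,\tr^gh$ and
\begin{equation}\label{eq:gauged}
\calN^g(h)=\Ric(g+h)+(g+h)+(\delta^{g+h})^*B^g(h).
\end{equation}
If $E=\Ric(g)+g$, then twice the linearization of $\calN^g$ at $0$ is
\begin{equation}\label{eq:L}
L^gh=\nabla^*\nabla h-2\Rc h+E\circ h+h\circ E .
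\end{equation}
Here $(\Rc h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Rc g=\Ric$.

We can now state the

\begin{bthm}
Let $p,q\geq2$ and $n=p+q+1$. There exist compact oriented hyperbolic
manifolds $N_1$, $N_2$ with totally geodesic boundary, of dimensions
$p+1$ and $q+1$, such that $M=\del(N_1\times N_2)$ carries a metric $g$
with $\Ric(g)=-g$ and with holonomy $\mathrm{SO}(n)$.

The manifold $M$ has smooth metrics of nonpositive sectional curvature.
However, no closed manifold homotopy equivalent to $M$ is locally
symmetric, or has an Einstein metric of nonpositive sectional curvature.

For each $(p,q)$ there are infinitely many such $(M,g)$, with distinct
homotopy types and pairwise non-isometric universal covers.
\end{bthm}

This is deduced from Theorem~\ref{th:general}, which allows an arbitrary
pattern of gluing. If $p,q\geq3$, that theorem applies to every flip
manifold whose pieces have wide enough collars. The required width depends
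on the fibres, on a lower bound for the injectivity radii of the pieces,
and logarithmically on the number of flips. We make no claim for narrow
collars. Nor does the method apply to the graph manifolds of \cite{FLS},
whose fibres are tori.

A word on conventions. Every hyperbolic manifold or orbifold of dimension
$d\geq2$ is scaled so that $\Ric=-g$, that is, to have curvature
$-1/(d-1)$. Tensors on an orbifold are invariant tensors in its
uniformizing charts. The integers $p,q\geq2$ are fixed throughout.

In \S~\ref{sec:flip} we define flip manifolds, describe their topology
and give examples. The model metric is constructed in
\S~\ref{sec:model}, and is used in \S~\ref{sec:approx} to define
approximate solutions. The uniform estimates for $L^g$ are proved in
\S~\ref{sec:linear}, and \S~\ref{sec:solve} completes the argument. An
appendix supplies the hyperbolic orbifolds with wide collars.

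\section{Flip manifolds}\label{sec:flip}

This section introduces the spaces on which we solve the Einstein
equation, together with the quantities on which the estimates depend.

\subsection*{Blocks and flips}
Let $N$ be a compact connected hyperbolic orbifold of dimension $d+1\geq3$
with nonempty totally geodesic boundary. Thus
$N=\Gamma\backslash\widetilde N$, where $\widetilde N\subset\HH^{d+1}$ is
a convex region bounded by disjoint hyperplanes. We say that $N$ has
\emph{collars of width $R$} if any two of these hyperplanes are at distance
greater than $2R$. Let $F$ be a component of $\del N$, with its normalized
metric $g_F$, and let $s$ be the distance to $F$. For $0\leq s\leq R$ the
metric of $N$ is then
\begin{equation}\label{eq:collar}
ds^2+a_d(s)^2g_F,\qquad
a_d(s)=\sqrt{\tfrac{d}{d-1}}\,\cosh\big(s/\sqrt d\big).
\end{equation}

The stabilizer of a boundary hyperplane $P$ has infinite index in
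$\Gamma$. Otherwise $\widetilde N$ would lie within bounded distance of
$P$, whereas it contains either a half-space or a second hyperplane.

\begin{defi}
A \emph{block} is a product $N\times F'$, where $N$ is as above, $F'$ is a
closed connected hyperbolic orbifold, and $(\dim N,\dim F')$ equals
$(p+1,q)$ or $(q+1,p)$. We call $N$ the \emph{base} and $F'$ the
\emph{fibre}.

A \emph{flip} between two distinct boundary components $F\times F'$ and
$G\times G'$ of blocks is a map $(x,y)\mapsto(\phi(y),\psi(x))$, where
$\phi:F'\to G$ and $\psi:F\to G'$ are isometries of the normalized
metrics.

A \emph{flip orbifold} is a closed connected orbifold obtained from
finitely many blocks by pairing all their boundary components by flips.
It is a \emph{flip manifold} if all bases and fibres are manifolds.
\end{defi}

For example, $\del(N_1\times N_2)$ is a flip orbifold, with one flip for
each component of $\del N_1\times\del N_2$. Note that in any flip orbifold
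each boundary component of a base is isometric to some fibre.

\begin{defi}
A base $\Gamma\backslash\widetilde N$ is \emph{$\nu$-thick} if each point
of $\widetilde N$ is moved a distance at most $1$ by no more than $\nu$
elements of $\Gamma$.

A closed hyperbolic orbifold is \emph{rigid} if it has dimension at least
$3$, or if it has dimension $2$ and carries no nonzero trace-free Codazzi
tensor.

Let $\calF$ be a finite set of rigid closed hyperbolic orbifolds. A flip
orbifold is \emph{of class $(\calF,\nu)$} if its fibres belong to $\calF$
and its bases are $\nu$-thick.
\end{defi}

On an oriented surface, trace-free Codazzi tensors are the real parts of
holomorphic quadratic differentials. Hence a $2$-orbifold whose group
contains a cocompact triangle group is rigid. Indeed, an invariant
differential descends to a quadratic differential on the sphere with at
most three simple poles, and so vanishes.

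The following supply of bases is constructed in the Appendix.

\begin{lemm}\label{le:wide}
For each $d\geq2$ there are a rigid closed hyperbolic $d$-orbifold $F_d$
and a number $\nu$ with the following property. For every $R$ there is a
$\nu$-thick base $O$ of dimension $d+1$, with collars of width $R$, whose
boundary consists of one or two copies of $F_d$. Moreover, $O$ has finite
orientable manifold covers with arbitrarily many boundary components.
\end{lemm}

\subsection*{Nonpositive curvature}
The next result contains the topological part of the Main Theorem. Its
proof follows the classical argument for the difference between smooth and
analytic metrics of nonpositive curvature, cf.\ \cite{BGS}.

\begin{prop}\label{pr:top}
Every flip manifold $M$ has a smooth metric of nonpositive sectional
curvature. On the other hand, $\pi_1M$ is not the fundamental group of a
closed manifold with a real analytic metric of nonpositive sectional
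curvature.
\end{prop}

\begin{proof}
For $d=p,q$, replace $a_d$ in (\ref{eq:collar}) by a smooth positive convex
function $f_d$ which is constant near $s=0$ and equals $a_d$ outside a
small neighbourhood of $0$. (Take $f_d'=\chi a_d'$, with $\chi$
nondecreasing from $0$ to $1$.) The bases then have nonpositive curvature
and are products near the boundary. Give each fibre $F'$ of dimension $d$
the metric $f_d(0)^2g_{F'}$. The flips become isometries, which proves the
first assertion.

The boundary components of the blocks are $\pi_1$-injective, so $\pi_1M$
acts on the Bass--Serre tree of the decomposition. Let $o$ be a vertex,
with stabilizer $\pi_1N\times\pi_1F'$, and take $b\neq1$ in $\pi_1F'$.
Then $b$ fixes all of the infinitely many edges at $o$. At an adjacent
vertex, the flip identifies $b$ with a nontrivial element of a boundary
subgroup of the base. Such an element preserves only one boundary
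hyperplane, since an isometry preserving two of them fixes their common
perpendicular. The fixed set of $b$ is therefore the star of $o$. It
follows that the centralizer $Z(b)$ fixes $o$, and so
$Z(b)\cong\pi_1N\times\ZZ$.

Now suppose that $\pi_1M$ acts freely and cocompactly on an analytic
Hadamard manifold. The set $\Min(b)$, on which the displacement of $b$ is
least, is closed and convex. The squared displacement is analytic, so
$\Min(b)$ contains every complete geodesic through two of its points. Thus
it is a totally geodesic submanifold without boundary. The group $Z(b)$
acts cocompactly on it, because only finitely many conjugates of $b$ have
bounded displacement at some point of a given compact set.

Hence $W=Z(b)\backslash\Min(b)$ is a closed manifold homotopy equivalent to
$N\times S^1$. If $\dim N=d+1$, then $N$ has the homotopy type of a
$d$-complex, so $\dim W\leq d+1$. Let $F$ be a component of $\del N$. The
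cover of $W$ corresponding to $\pi_1F\times\ZZ$ is a noncompact connected
manifold of dimension at most $d+1$. It is also homotopy equivalent to
$F\times S^1$. This is impossible, since
$H_{d+1}(F\times S^1;\ZZ/2)\neq0$.
\end{proof}

\section{The model metric}\label{sec:model}

We now construct the Einstein metric which interpolates between the two
sides of a flip.

\subsection*{The equations}
Let $(F_1,g_1)$ and $(F_2,g_2)$ be hyperbolic, of dimensions $p$ and $q$,
and consider on $\RR\times F_1\times F_2$ the metric
\begin{equation}\label{eq:model}
g_0=dt^2+e^{2u(t)}g_1+e^{2v(t)}g_2 .
\end{equation}
Its curvature operator is diagonal in any orthonormal frame adapted to the
three factors. Planes spanned by $\del_t$ and a vector tangent to $F_1$
or $F_2$ have curvature $-\alpha$ or $-\beta$. Planes tangent to $F_1$ or
$F_2$ have curvature $-\kappa$ or $-\lambda$. Planes spanned by one vector
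from each $F_i$ have curvature $\mu$. Here
\begin{gather*}
\alpha=u''+u'^2,\qquad \beta=v''+v'^2,\qquad \mu=-u'v',\\
\kappa=\frac{e^{-2u}}{p-1}+u'^2,\qquad
\lambda=\frac{e^{-2v}}{q-1}+v'^2 .
\end{gather*}
The equation $\Ric(g_0)=-g_0$ is therefore
\begin{equation}\label{eq:einstein}
\alpha+(p-1)\kappa-q\mu=1,\qquad
\beta+(q-1)\lambda-p\mu=1,\qquad
p\alpha+q\beta=1 .
\end{equation}

Put $\rho=e^{pu+qv}$ and $H=pu'+qv'$. The first two equations read
\begin{equation}\label{eq:ode}
(\rho u')'=\rho\,(1-e^{-2u}),\qquad (\rho v')'=\rho\,(1-e^{-2v}).
\end{equation}
Given these, the third is equivalent to the constraint
\begin{equation}\label{eq:constraint}
pu'^2+qv'^2=H^2+U(u,v),
\end{equation}
where
\[
U(x,y)=pe^{-2x}+qe^{-2y}-(p+q-1).
\]
Along a solution of (\ref{eq:ode}), the difference $D$ of the two sides of
(\ref{eq:constraint}) satisfies $D'=-2HD$. So the constraint holds for all
$t$ if it holds initially. In that case the third equation gives
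\begin{equation}\label{eq:H}
H'=1-pu'^2-qv'^2 .
\end{equation}
The system is unchanged if we reverse $t$ and exchange $(u,p)$ with
$(v,q)$. We use this symmetry without further comment.

\subsection*{The shooting argument}

\begin{prop}\label{pr:exist}
There is a solution of (\ref{eq:einstein}), defined on all of $\RR$, with
\[
u>0,\qquad v>0,\qquad u'>0>v',\qquad tH(t)\geq0 .
\]
\end{prop}

\begin{proof}
Let $\Omega=\{(x,y):x\geq0,\ y\geq0,\ U(x,y)\geq0\}$. This is a compact
curvilinear triangle, bounded by segments of the two axes and by an arc on
which $U=0$. For $(x,y)\in\Omega$, solve (\ref{eq:ode}) on its maximal
interval with
\[
u(0)=x,\quad v(0)=y,\quad u'(0)=\sigma/p,\quad v'(0)=-\sigma/q,
\]
where $\sigma\geq0$ and $\sigma^2(1/p+1/q)=U(x,y)$. These data depend
continuously on $(x,y)$, and satisfy $H(0)=0$ and (\ref{eq:constraint}).

Define four subsets of $\Omega$ by the following conditions:
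\begin{align*}
P^+&:\ v>0,\ v'>0\ \text{ at some }t>0; &
Q^+&:\ v<0,\ v'<0\ \text{ at some }t>0;\\
P^-&:\ u>0,\ u'<0\ \text{ at some }t<0; &
Q^-&:\ u<0,\ u'>0\ \text{ at some }t<0.
\end{align*}
They are relatively open. By (\ref{eq:ode}), each pair of inequalities
persists as $|t|$ increases, so $P^\pm\cap Q^\pm=\emptyset$.

On the side $y=0$ we are in $Q^+$, except at the endpoint where $U=0$;
there $v\equiv0$. On the arc we have $v'(0)=0$, so we are in $P^+$ except
at that same endpoint. Similarly, apart from their common endpoint, the
side $x=0$ lies in $Q^-$ and the arc lies in $P^-$.

The continuous functions
\[
f^\pm=\dist(\,\cdot\,,\Omega\setminus P^\pm)
-\dist(\,\cdot\,,\Omega\setminus Q^\pm)
\]
are positive on $P^\pm$, negative on $Q^\pm$, and zero elsewhere. Thus
$f^+\leq0$ on $y=0$, $f^-\leq0$ on $x=0$, and both are nonnegative on the
arc. Divide the arc into two halves, and so regard $\Omega$ as a square.
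The Poincar\'e--Miranda theorem then gives a common zero of $f^+$ and
$f^-$. Every boundary point lies in one of the four sets, so this zero is
an interior point. For it, $x$, $y$ and $\sigma$ are all positive.

Consider the corresponding solution for $t\geq0$. By (\ref{eq:ode}), $u$
and $u'$ remain positive. Suppose there is a first time at which $v$ or
$v'$ vanishes. If only $v'$ vanishes we are in $P^+$, and if only $v$
vanishes we are in $Q^+$. If both vanish then $v\equiv0$. All three cases
are excluded, so $v>0>v'$. The same argument applies for $t\leq0$.

Finally, $U(u,v)\leq1$ because $u,v>0$. Hence (\ref{eq:constraint}) and
(\ref{eq:H}) give $-H^2\leq H'\leq1$. It follows that $H(t)$ lies between
$0$ and $t$, and that $pu'^2+qv'^2\leq t^2+1$. The solution therefore
exists for all time.
\end{proof}

We fix one such solution from now on. Observe that $\mu>0$ everywhere.

\subsection*{Signs of the curvatures}

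\begin{lemm}\label{le:signs}
The function $\alpha$ is increasing and $\beta$ is decreasing. Moreover,
$0<\alpha<1/p$ and $0<\beta<1/q$.
\end{lemm}

\begin{proof}
For $t\leq0$ we have $u''=-Hu'+1-e^{-2u}>0$, so $\alpha>0$ there.
Similarly $\beta>0$ for $t\geq0$.

Set $A=\alpha+\mu$ and $B=\beta+\mu$. Differentiating the definitions of
$\kappa$ and $\mu$ gives
\begin{equation}\label{eq:kappa}
\kappa'=2u'(\alpha-\kappa),\qquad \mu'=-v'A-u'B .
\end{equation}
By (\ref{eq:einstein}) we have $(p-1)(\kappa-\alpha)=qB$. Differentiating
the first and third equations in (\ref{eq:einstein}) now yields
\begin{equation}\label{eq:alpha}
\alpha'=q\,(u'B-v'A),\qquad \beta'=-p\,(u'B-v'A).
\end{equation}
Consequently
\[
A'=-(q+1)v'A+(q-1)u'B,\qquad B'=(p-1)v'A-(p+1)u'B .
\]

We already know that $B>0$ on $[0,\infty)$ and $A>0$ on $(-\infty,0]$. At
a first positive zero of $A$ we would have $A'=(q-1)u'B>0$, which is
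impossible. At a last negative zero of $B$ we would have
$B'=(p-1)v'A<0$, which is also impossible. So $A$ and $B$ are positive on
$\RR$, and (\ref{eq:alpha}) gives the monotonicity. Hence $\alpha$ and
$\beta$ are positive everywhere. The upper bounds follow from
$p\alpha+q\beta=1$.
\end{proof}

\subsection*{The two ends}

\begin{lemm}\label{le:ends}
For large positive $t$, the relation $e^u=a_p(s)$ defines a coordinate $s$,
in terms of which
\[
g_0=(1+w)\,ds^2+a_p(s)^2g_1+e^{2v}g_2 .
\]
The functions $w$ and $v$, and all their derivatives, are
$\calO(e^{-\sqrt p\,s})$. The same statement holds for large negative $t$,
with $(u,p,g_1)$ and $(v,q,g_2)$ exchanged.
\end{lemm}

\begin{proof}
By Lemma~\ref{le:signs}, $\alpha$ has a positive limit $\alpha_\infty$ as
$t\to\infty$. Since $u'>0$ and $u''=\alpha-u'^2$, it follows that
$u'\to\sqrt{\alpha_\infty}$. By (\ref{eq:ode}), $\rho|v'|$ is decreasing.
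Thus $v'=\calO(e^{-pu})$, and $H$ is bounded on $[0,\infty)$.

The function $v$ decreases to a limit $v_\infty\geq0$, and
$v''=-Hv'+1-e^{-2v}$ tends to $1-e^{-2v_\infty}$. As $v'\to0$, this forces
$v_\infty=0$. Integrating the bound for $v'$ gives $v=\calO(e^{-pu})$. We
also see that $\beta\to0$, so that $\alpha_\infty=1/p$.

Next, (\ref{eq:einstein}) and (\ref{eq:kappa}) give
\[
(\kappa-1/p)'=-2pu'\,(\kappa-1/p)+2qu'\mu .
\]
Multiply by $e^{2pu}$ and integrate, using $\mu=\calO(e^{-pu})$. The result
is $\kappa-1/p=\calO(e^{-pu})$. By (\ref{eq:ode}), all derivatives of $u'$
and $v'$ are bounded. Differentiating the equations for $v$ and
$\kappa-1/p$ then shows that all their derivatives are $\calO(e^{-pu})$ as
well.

Finally,
\[
\Big(\frac{du}{ds}\Big)^2=\frac1p-\frac{e^{-2u}}{p-1},\qquad
\Big(\frac{du}{dt}\Big)^2=\kappa-\frac{e^{-2u}}{p-1}.
\]
Therefore $w=(dt/ds)^2-1=-(\kappa-1/p)/u'^2$. Since $e^{-pu}$ is comparable
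to $e^{-\sqrt p\,s}$, the lemma follows.
\end{proof}

\begin{coro}\label{co:kappa}
On all of $\RR$,
\[
\kappa\leq\frac1p+\frac{e^{-2u}}{p(p-1)},\qquad
\lambda\leq\frac1q+\frac{e^{-2v}}{q(q-1)} .
\]
In particular, on $t\geq0$ we have $\kappa\leq1-c$ for some $c>0$, and
$\lambda\leq1/(q-1)$.
\end{coro}

\begin{proof}
By (\ref{eq:kappa}) and Lemma~\ref{le:signs},
$(e^{2u}\kappa)'=2u'e^{2u}\alpha\leq(e^{2u})'/p$. As $t\to-\infty$, both
$u$ and $u'$ tend to $0$, so $e^{2u}\kappa\to1/(p-1)$. Integration gives
the first inequality, and the second is symmetric to it. For the last
assertion, use that $u\geq u(0)>0$ when $t\geq0$, and that $v>0$.
\end{proof}

\section{Approximately Einstein metrics}\label{sec:approx}

Let $M$ be a flip orbifold of class $(\calF,\nu)$ with $m$ flips, all of
whose bases have collars of width $R$. From now on, $c$ and $C$ denote
positive constants depending only on $\calF$ and $\nu$, and $R$ is large in
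terms of these data. We put
\[
\e=\sqrt m\,e^{-R/2}.
\]

Consider a flip with cross-section $F_1\times F_2$. On one side of it lies
a block $N\times F_2$ with $F_1\subset\del N$, whose metric on the collar
is $ds^2+a_p(s)^2g_1+g_2$. On the other side lies a block $N'\times F_1$
with $F_2\subset\del N'$. Remove the two collars $\{s<R\}$, and insert the
part of the model (\ref{eq:model}) which lies between the hypersurfaces
$\{s=R\}$ in its two ends. We call this part a \emph{neck}. The operation
does not change the diffeomorphism type of $M$.

Fix a cutoff function $\chi$, with values in $[0,1]$, which equals $1$ on
$(-\infty,-1]$ and vanishes on $[-1/2,\infty)$. In the notation of
Lemma~\ref{le:ends}, replace $g_0$ on the positive end of the neck by
\begin{equation}\label{eq:cutoff}
\big(1+\chi(s-R)\,w\big)\,ds^2+a_p(s)^2g_1+e^{2\chi(s-R)v}g_2 ,
\end{equation}
and do the same on the negative end. Together with the product metrics on
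what remains of the blocks, this defines a smooth metric $\bg$ on $M$.

\begin{lemm}\label{le:charts}
There is $r\geq c$ such that every point of $M$ is the centre of a
uniformizing chart which is a ball of radius $2r$. In these charts the
coefficients of $\bg$ and $\bg^{-1}$ are bounded in every $C^j$, by
constants depending only on $j$, $p$ and $q$. Each chart maps to $M$ with
multiplicity at most $C$.
\end{lemm}

\begin{proof}
Every point lies at a definite distance inside either a neck or the region
$\{s\geq R-2\}$ of a block. In the first case, take a ball in the universal
cover of the neck. The bounds on $\bg$ hold because $u$ and $v$ are
nonnegative and their derivatives are bounded. The multiplicity is bounded
because $F_1,F_2\in\calF$ and the warping factors are at least $1$.

In the second case, take a ball in the product of the universal covers of
the base and the fibre. There $\bg$ is close to the product metric, and the
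multiplicity is bounded because the base is $\nu$-thick and the fibre lies
in $\calF$.
\end{proof}

We define H\"older norms by taking the supremum over these charts. For
symmetric $2$-tensors we use the two norms
\[
\|f\|_0=\|f\|_{C^{0,1/2}}+\|f\|_{L^2},\qquad
\|h\|_2=\|h\|_{C^{2,1/2}}+\|h\|_{L^2}+\|\nabla h\|_{L^2}.
\]

\begin{lemm}\label{le:error}
The tensor $E=\Ric(\bg)+\bg$ satisfies $\|E\|_0\leq C\e$.
\end{lemm}

\begin{proof}
It is supported in the $2m$ regions $\{R-1\leq s\leq R\}$. Consider such a
region, on a side where the base has dimension $d+1$. By
Lemma~\ref{le:ends}, $\bg$ differs there from the Einstein product metric
by $\calO(e^{-\sqrt d\,R})$ in $C^3$. The volume of the region is at most
$Ca_d(R)^d\leq Ce^{\sqrt d\,R}$. Hence $\|E\|_{C^1}\leq Ce^{-R}$ and
$\|E\|_{L^2}^2\leq Cme^{-R}$.
\end{proof}

\section{The linearized operator}\label{sec:linear}

We prove next that $L=L^{\bg}$ has an inverse whose norm is bounded
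independently of $M$.

\subsection*{The curvature term}
Write $(d^\nabla h)_{ijk}=\nabla_ih_{jk}-\nabla_jh_{ik}$. Integrating by
parts and commuting derivatives gives, as in \cite{Koi},
\[
\|\nabla h\|_{L^2}^2=\tfrac12\|d^\nabla h\|_{L^2}^2+\|\delta h\|_{L^2}^2
+\int_M\langle\Rc h-\Ric\circ h,h\rangle .
\]
Combined with (\ref{eq:L}), this becomes
\begin{equation}\label{eq:koiso}
\int_M\langle Lh,h\rangle=\tfrac12\|d^\nabla h\|_{L^2}^2+\|\delta h\|_{L^2}^2
+\int_M\big(Q(h)+\langle E\circ h,h\rangle\big),
\end{equation}
where $Q(h)=|h|^2-\langle\Rc h,h\rangle$.

At a point of the model, let $k_i$ be the trace-free part of the
restriction of $h$ to $TF_i$. The same notation applies to a block
$N\times F_2$ with its product metric. There we take for $\del_t$ any unit
vector tangent to $N$, and for $TF_1$ its orthogonal complement in $TN$.
The curvature then has the form described in \S~\ref{sec:model}, with
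\[
\alpha=\kappa=1/p,\qquad \beta=\mu=0,\qquad \lambda=1/(q-1).
\]

\begin{lemm}\label{le:pointwise}
On the model and on each block,
\[
Q(h)\geq\tfrac13|h-k_1-k_2|^2+(1-\kappa)|k_1|^2+(1-\lambda)|k_2|^2 .
\]
\end{lemm}

\begin{proof}
In both cases (\ref{eq:einstein}) holds, $\mu\geq0$, and $\alpha$ and
$\beta$ lie in $[0,1/2]$. This is all that we use.

Choose an adapted orthonormal frame in which $k_1$ and $k_2$ are diagonal,
and let $K_{ij}$ be the sectional curvatures of its coordinate planes.
Since the curvature operator is diagonal,
\begin{equation}\label{eq:Q}
Q(h)=\sum_ih_{ii}^2-\sum_{i\neq j}K_{ij}h_{ii}h_{jj}
+\sum_{i\neq j}(1+K_{ij})h_{ij}^2 .
\end{equation}
The only entries in the last sum are those between different factors.
Their coefficients $1-\alpha$, $1-\beta$ and $1+\mu$ are at least $1/2$.

Put $x=h(\del_t,\del_t)$, and let $y$ and $z$ be the averages of the
diagonal entries along $F_1$ and $F_2$. The first two sums in (\ref{eq:Q})
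split as
\[
(1-\kappa)|k_1|^2+(1-\lambda)|k_2|^2+Q_0(x,y,z),
\]
where $Q_0$ is their value when $k_1=k_2=0$. Since $\sum_{j\neq i}K_{ij}=-1$,
these two sums together equal $-\sum_{i<j}K_{ij}(h_{ii}+h_{jj})^2$.
Therefore
\begin{multline*}
Q_0=p\alpha(x+y)^2+q\beta(x+z)^2\\
+2p(p-1)\kappa y^2+2q(q-1)\lambda z^2-pq\mu(y+z)^2 .
\end{multline*}
Now $(y+z)^2\leq2y^2+2z^2$. Moreover, by (\ref{eq:einstein}),
\[
(p-1)\kappa-q\mu=1-\alpha\geq\tfrac12,\qquad
(q-1)\lambda-p\mu=1-\beta\geq\tfrac12 .
\]
It follows that
\[
Q_0\geq p\alpha(x+y)^2+q\beta(x+z)^2+py^2+qz^2 .
\]
Finally, $p\alpha+q\beta=1$ gives
\[
x^2\leq2p\alpha(x+y)^2+2q\beta(x+z)^2+2y^2+2z^2\leq2Q_0 .
\]
Hence $x^2+py^2+qz^2\leq3Q_0$, as required.
\end{proof}

\subsection*{Surface fibres}
If $q=2$, the coefficient $1-\lambda$ vanishes on the block $N\times F_2$.
The missing term is recovered from the derivative in (\ref{eq:koiso}), by
the following estimate.

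\begin{lemm}\label{le:surface}
Let $F\in\calF$ have dimension $2$. If $k$ is a trace-free symmetric tensor
and $z$ is a function on $F$, then
\[
\|k\|_{L^2}\leq C\big(\|d^\nabla(k+zg_F)\|_{L^2}+\|z\|_{L^2}\big).
\]
\end{lemm}

\begin{proof}
On trace-free tensors, $d^\nabla$ is locally the $\bar\del$ operator on
quadratic differentials. It is thus elliptic of order one, and it is
injective because $F$ is rigid. So
$\|k\|_{L^2}\leq C\|d^\nabla k\|_{H^{-1}}$. It remains to note that
$\|d^\nabla(zg_F)\|_{H^{-1}}\leq C\|z\|_{L^2}$.
\end{proof}

\subsection*{The uniform inverse}

\begin{prop}\label{pr:gap}
If $\e$ is sufficiently small, then every symmetric $2$-tensor $h$ on $M$
satisfies
\[
\int_M\langle Lh,h\rangle\geq c\big(\|h\|_{L^2}^2+\|\nabla h\|_{L^2}^2\big).
\]
\end{prop}

\begin{proof}
Cut $M$ along the central slices $\{t=0\}$ of the necks. Each component
$V$ consists of a truncated block together with the adjacent half-necks. By
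symmetry we may suppose that the block is $N\times F_2$, and that $t\geq0$
on these half-necks. By (\ref{eq:cutoff}), $V$ is a warped product
\[
V=\widehat N\times F_2,\qquad \bg=\hat g+e^{2\hat v}g_2,
\]
where $\hat v$ is a function on $\widehat N$ with $0\leq\hat v\leq v(0)$ and
$|d\hat v|\leq C$.

Let $k$ be the trace-free part of the restriction of $h$ to $TF_2$, and put
$h^\perp=h-k$. We claim that
\begin{equation}\label{eq:piece}
\int_V\big(\tfrac12|d^\nabla h|^2+Q(h)\big)\geq(c-C\e)\int_V|h|^2 .
\end{equation}
Apply Lemma~\ref{le:pointwise} and Corollary~\ref{co:kappa} on the parts of
$V$ where $\bg$ is the model or the product metric. In the cutoff regions,
the curvature of $\bg$ differs by $\calO(\e)$ from that of the product. We
obtain, everywhere on $V$,
\begin{equation}\label{eq:onV}
Q(h)\geq c\,|h^\perp|^2+\frac{q-2}{q-1}\,|k|^2-C\e|h|^2 .
\end{equation}
If $q\geq3$, this already proves (\ref{eq:piece}).

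Suppose that $q=2$. The slices $\{\xi\}\times F_2$ have second fundamental
form $-\bg\otimes\nabla\hat v$. Let $h_F=k+z\,\bg|_{TF_2}$ be the
restriction of $h$ to a slice. Its intrinsic covariant derivative differs
from the tangential part of $\nabla h$ only by terms involving
$h(\nabla\hat v,\cdot)|_{TF_2}$. These are components of $h^\perp$, and so
is $z$. Thus, with $d^F$ denoting the operator $d^\nabla$ of the slice,
\[
|d^Fh_F|+|z|\leq C\big(|d^\nabla h|+|h^\perp|\big).
\]
The metric of the slice is $g_2$ multiplied by a constant between $1$ and
$e^{2v(0)}$. We may therefore apply Lemma~\ref{le:surface} on each slice
and integrate over $\widehat N$, which gives
\[
\int_V|k|^2\leq C\int_V\big(|d^\nabla h|^2+|h^\perp|^2\big).
\]
Together with (\ref{eq:onV}), this proves (\ref{eq:piece}).

Sum (\ref{eq:piece}) over all components $V$, and use (\ref{eq:koiso}) and
Lemma~\ref{le:error}. For small $\e$ we get
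$\int\langle Lh,h\rangle\geq c\|h\|_{L^2}^2$. Since the curvature is
bounded, (\ref{eq:L}) also gives
$\|\nabla h\|_{L^2}^2\leq\int\langle Lh,h\rangle+C\|h\|_{L^2}^2$. The two
inequalities together prove the proposition.
\end{proof}

\begin{coro}\label{co:inverse}
If $\e$ is sufficiently small, then $L:C^{2,1/2}\to C^{0,1/2}$ is an
isomorphism, and $\|h\|_2\leq C\|Lh\|_0$.
\end{coro}

\begin{proof}
The operator $L$ is elliptic, self-adjoint and positive on a closed
orbifold, so it is invertible. Proposition~\ref{pr:gap} gives
\[
\|h\|_{L^2}+\|\nabla h\|_{L^2}\leq C\|Lh\|_{L^2}.
\]
In each chart of Lemma~\ref{le:charts} we have the interior estimate
\[
\|h\|_{C^{2,1/2}(B_r)}\leq
C\big(\|Lh\|_{C^{0,1/2}(B_{2r})}+\|h\|_{L^2(B_{2r})}\big).
\]
The chart has bounded multiplicity, so the last term is at most
$C\|h\|_{L^2(M)}$.
\end{proof}

\section{The Einstein metric}\label{sec:solve}

It remains to correct $\bg$ to an exact solution.

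\begin{theo}\label{th:general}
Given $\calF$ and $\nu$, there is a number $R_0$ with the following
property. Let $M$ be a flip orbifold of class $(\calF,\nu)$ with $m$ flips,
whose bases have collars of width $R\geq R_0+\log m$. Then $M$ carries a
smooth metric $g$ with
\[
\Ric(g)=-g,\qquad \|g-\bg\|_2\leq C\sqrt m\,e^{-R/2}.
\]
The operator $L^g$ is positive on $M$, and the restricted holonomy group of
$g$ is $\mathrm{SO}(n)$.
\end{theo}

\begin{proof}
The hypothesis says that $\e\leq e^{-R_0/2}$, so we may take $\e$ as small
as we please. Expand (\ref{eq:gauged}) as
\[
\calN^{\bg}(h)=E+\tfrac12Lh+\calS(h).
\]
The remainder $\calS(h)$ is a sum of contractions of $h\otimes\nabla^2h$,
$\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients
which are universal smooth functions of $h$.

In each of these terms, and in their differences, we can measure a factor
with at most one derivative in $L^2$ and the others uniformly. Thus, for
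$h_1$ and $h_2$ of small norm,
\[
\|\calS(h_1)-\calS(h_2)\|_0\leq
C\big(\|h_1\|_2+\|h_2\|_2\big)\,\|h_1-h_2\|_2 .
\]
By Lemma~\ref{le:error} and Corollary~\ref{co:inverse}, the map
$h\mapsto-2L^{-1}(E+\calS(h))$ is a contraction of a ball
$\{\|h\|_2\leq C\e\}$ into itself. Its fixed point solves
$\calN^{\bg}(h)=0$, and is smooth by elliptic regularity.

Set $g=\bg+h$ and $\omega=B^{\bg}(h)$. The Bianchi identity gives
$B^g(\Ric(g)+g)=0$. Applying $B^g$ to the equation, we therefore find, as
in \cite{Biq}, that
\[
0=2B^g(\delta^g)^*\omega=\nabla^*\nabla\omega-\Ric(g)\,\omega .
\]
Since $g$ is $C^2$-close to $\bg$, its Ricci curvature is negative. Hence
$\omega=0$ and $\Ric(g)=-g$.

The quadratic forms of $L^g$ and $L^{\bg}$ differ by at most $C\e$ times
the square of the $H^1$ norm. So $L^g$ is positive, by
Proposition~\ref{pr:gap}.

On a central slice, the eigenvalues $-\alpha$, $-\beta$, $-\kappa$,
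$-\lambda$, $\mu$ of the curvature operator of $\bg$ are fixed nonzero
numbers. For small $\e$, the curvature operator of $g$ is therefore
invertible there. Its image lies in the holonomy algebra, which must then
be all of $\mathfrak{so}(n)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For large $R$, take the bases $O_1$ and $O_2$ given by Lemma~\ref{le:wide}
for $d=p$ and $d=q$. The flip orbifold $\del(O_1\times O_2)$ has at most
four flips, and its class $(\calF,\nu)$ does not depend on $R$. By
Theorem~\ref{th:general} it is Einstein.

Let $N_i\to O_i$ be finite orientable manifold covers. Then
$M=\del(N_1\times N_2)$ is an oriented flip manifold which covers
$\del(O_1\times O_2)$. The pulled back metric $g$ is Einstein and has
holonomy $\mathrm{SO}(n)$.

Einstein metrics are real analytic in harmonic coordinates \cite{DK}. An
aspherical locally symmetric space is also analytic, and has nonpositive
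curvature. The second paragraph of the theorem therefore follows from
Proposition~\ref{pr:top}.

To distinguish the examples, let $Z\subset M$ be the set on which the
curvature operator of $g$ has an eigenvalue at least $\mu(0)/2$. The blocks
have nonpositive curvature operator, and $\mu(t)\to0$ as $|t|\to\infty$.
So, for large $R$, the set $Z$ contains the central slices and lies within
a bounded distance of them. The number $\max_M\dist(\,\cdot\,,Z)$ is thus
finite, and tends to infinity with $R$. It depends only on the universal
cover of $(M,g)$.

Finally, suppose that $\del N_i$ has $l_i$ components. The dual graph of
the decomposition of $M$ is the complete bipartite graph on $l_1$ and $l_2$
vertices, so $b_1(M)\geq(l_1-1)(l_2-1)$. By Lemma~\ref{le:wide}, we can let
$l_1$ and $l_2$ tend to infinity together with $R$. A subsequence then has
distinct homotopy types and pairwise non-isometric universal covers.
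\end{proof}

\appendix
\section{Hyperbolic orbifolds with wide collars}

Here we prove Lemma~\ref{le:wide}. The separability argument is due to
Long \cite{Lon} and Bergeron \cite{Ber}, and is used in a similar way in
\cite{HJ}.

We first need a cocompact discrete group $\Gamma$ of isometries of
$\HH^{d+1}$ and a spacelike vector $e$ in Minkowski space, with the
following property: the group $\Lambda=\{\gamma\in\Gamma:\gamma e=e\}$ acts
cocompactly on the hyperplane $P=e^\perp$, and the quotient $F_d$ is rigid.

If $d\geq3$, let $\Gamma$ be the group of automorphisms over $\ZZ[\sqrt2]$
of the form
\[
-\sqrt2\,x_0^2+x_1^2+\dots+x_{d+1}^2
\]
which preserve each sheet of the hyperboloid, and let $e$ be the last basis
vector. Then $\Lambda$ is the corresponding group in one dimension less.
The Galois conjugate form is definite, so both groups are discrete and
cocompact \cite{BHC}.

If $d=2$, consider a triangular prism with the following dihedral angles:
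$\pi/4$ along the three lateral edges, $\pi/2$ along the three bottom
edges, and $\pi/2$, $\pi/2$, $\pi/3$ along the top edges. The angles at
each vertex add up to more than $\pi$, the lateral angles add up to less
than $\pi$, and the six remaining angles are not all right angles. By
Andreev's theorem \cite{Andr}, this is a compact Coxeter polyhedron in
$\HH^3$. Let $\Gamma$ be its reflection group, and let $e$ be normal to the
bottom face. The reflections in the lateral faces fix $e$, so $\Lambda$
contains the $(4,4,4)$ triangle group. Hence $F_2$ is compact and rigid.

The subgroup $\Lambda$ is separable in $\Gamma$. Indeed, the entries of $e$
and of the elements of $\Gamma$ lie in a finitely generated commutative
ring, and such a ring is residually finite. If $\gamma e\neq e$, then
$\gamma e\not\equiv e$ modulo some ideal of finite index. The stabilizer of
$e$ modulo this ideal has finite index, contains $\Lambda$, and does not
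contain $\gamma$.

Now fix $R$, and choose a compact set $K\subset P$ with $\Lambda K=P$. Only
finitely many $\gamma\in\Gamma\setminus\Lambda$ satisfy
$\dist(K,\gamma K)\leq2R+1$. Choose a subgroup $\Gamma'$ of finite index
which contains $\Lambda$ and none of these elements. Then
\[
\dist(P,\gamma P)>2R\qquad\text{for all }\gamma\in\Gamma'\setminus\Lambda .
\]
So $F_d=\Lambda\backslash P$ is a two-sided embedded hypersurface in the
closed orbifold $\Gamma'\backslash\HH^{d+1}$. Cut along it, and let $O$ be a
component of the result. Its boundary consists of one or two copies of
$F_d$, and it has collars of width $R$. Its group is a subgroup of the
fixed cocompact group $\Gamma$, so $O$ is $\nu$-thick with $\nu$
independent of $R$.

Finally, $\Lambda$ is separable and of infinite index in the group of $O$.
It is therefore contained in subgroups of arbitrarily large finite index
$l$. By Selberg's lemma, each of these contains a torsion-free,
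orientation-preserving subgroup which is normal and of finite index in the
group of $O$. The corresponding manifold cover of $O$ has at least $l$
boundary components. \qed

\begin{thebibliography}{99}

\bibitem{And}
M.~T. Anderson.
\newblock Dehn filling and Einstein metrics in higher dimensions.
\newblock {\em J. Differential Geom.}, 73:219--261, 2006.

\bibitem{Andr}
E.~M. Andreev.
\newblock On convex polyhedra in Lobachevskii spaces.
\newblock {\em Mat. Sb.}, 81(123):445--478, 1970.

\bibitem{Aub}
T.~Aubin.
\newblock \'Equations du type Monge--Amp\`ere sur les vari\'et\'es
k\"ahl\'eriennes compactes.
\newblock {\em Bull. Sci. Math.}, 102:63--95, 1978.

\bibitem{BGS}
W.~Ballmann, M.~Gromov, and V.~Schroeder.
\newblock {\em Manifolds of nonpositive curvature}.
\newblock Birkh\"auser, Boston, 1985.

\bibitem{Bam}
R.~H. Bamler.
\newblock Construction of Einstein metrics by generalized Dehn filling.
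\newblock {\em J. Eur. Math. Soc.}, 14:887--909, 2012.

\bibitem{Ber}
N.~Bergeron.
\newblock Premier nombre de Betti et spectre du laplacien de certaines
vari\'et\'es hyperboliques.
\newblock {\em Enseign. Math.}, 46:109--137, 2000.

\bibitem{Bes}
A.~L. Besse.
\newblock {\em Einstein manifolds}.
\newblock Springer-Verlag, Berlin, 1987.

\bibitem{Biq}
O.~Biquard.
\newblock M\'etriques d'Einstein asymptotiquement sym\'etriques.
\newblock {\em Ast\'erisque}, 265, 2000.

\bibitem{Boh}
C.~B\"ohm.
\newblock Non-compact cohomogeneity one Einstein manifolds.
\newblock {\em Bull. Soc. Math. France}, 127:135--177, 1999.

\bibitem{BHC}
A.~Borel and Harish-Chandra.
\newblock Arithmetic subgroups of algebraic groups.
\newblock {\em Ann. of Math.}, 75:485--535, 1962.

\bibitem{DK}
D.~M. DeTurck and J.~L. Kazdan.
\newblock Some regularity theorems in Riemannian geometry.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 14:249--260, 1981.

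\bibitem{DiC}
L.~F. Di~Cerbo.
\newblock Extended graph 4-manifolds, and Einstein metrics.
\newblock arXiv:2106.13279.

\bibitem{FP}
J.~Fine and B.~Premoselli.
\newblock Examples of compact Einstein four-manifolds with negative
curvature.
\newblock {\em J. Amer. Math. Soc.}, 33:991--1038, 2020.

\bibitem{FLS}
R.~Frigerio, J.-F. Lafont, and A.~Sisto.
\newblock Rigidity of high dimensional graph manifolds.
\newblock {\em Ast\'erisque}, 372, 2015.

\bibitem{HJ}
U.~Hamenst\"adt and F.~J\"ackel.
\newblock Negatively curved Einstein metrics on Gromov--Thurston manifolds.
\newblock arXiv:2411.12956.

\bibitem{KL}
M.~Kapovich and B.~Leeb.
\newblock 3-manifold groups and nonpositive curvature.
\newblock {\em Geom. Funct. Anal.}, 8:841--852, 1998.

\bibitem{Koi}
N.~Koiso.
\newblock Non-deformability of Einstein metrics.
\newblock {\em Osaka J. Math.}, 15:419--433, 1978.

\bibitem{LeB}
C.~LeBrun.
\newblock An overview of Einstein 4-manifolds.
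\newblock arXiv:2609.03033.

\bibitem{Lon}
D.~D. Long.
\newblock Immersions and embeddings of totally geodesic surfaces.
\newblock {\em Bull. London Math. Soc.}, 19:481--484, 1987.

\bibitem{MM}
J.~Maldacena and L.~Maoz.
\newblock Wormholes in AdS.
\newblock {\em J. High Energy Phys.}, 2004(02):053, 2004.

\bibitem{Yau}
S.-T. Yau.
\newblock On the Ricci curvature of a compact K\"ahler manifold and the
complex Monge--Amp\`ere equation, I.
\newblock {\em Comm. Pure Appl. Math.}, 31:339--411, 1978.

\end{thebibliography}
\end{document}
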